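\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}

\newcommand\bC{\mathbb C}
\newcommand\bM{\mathbb M}
\newcommand\bQ{\mathbb Q}
\newcommand\bZ{\mathbb Z}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\Kb{\overline K}
\newcommand\cG{\mathcal G}
\newcommand\cY{\mathcal Y}
\DeclareMathOperator\homology{H}
\renewcommand\H{\homology}
\renewcommand\d{\mathrm d}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\VBr{VBr}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Tr{Tr}

\title{The Vertex Brauer Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
This paper attaches a class in $\H^3(K,\mu^{\otimes 2})$ to a holomorphic vertex operator algebra over a field $K$ of characteristic zero, assuming that the algebra is a form of a unitary one defined over a number field. The class is the complete obstruction to relating two forms of one algebra by orbifolds defined over $K$, after tensoring with copies of the $E_8$ theory. It follows that the Morita classes in the orbifold family of $E_8$ form a group isomorphic to $\H^3(K,\mu^{\otimes 2})$. This proves Johnson-Freyd's vertex Brauer group conjecture for that family. On forms of $E_8$ the class is the Rost invariant, up to a unit, and on forms of the moonshine module it is given by the moonshine anomaly.
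\end{abstract}
\maketitle

\section{Introduction}

A finite group acting on a matrix algebra has an anomaly in degree two. When the group is a Galois group acting semilinearly, the anomaly is the Brauer class, and it classifies forms of matrix algebras up to Morita equivalence. A finite group $G$ acting on a holomorphic vertex operator algebra (VOA) $V$ has an anomaly $\omega(V)\in\H^3(G,\mathrm U(1))$, one degree higher. Johnson-Freyd showed that the anomaly $\omega^\natural$ of the Monster $\bM$ on the moonshine module $V^\natural$ has order $24$, and suggested that the number $24$ has an arithmetic origin \cite{JF17}. In \cite{JF18} he explained it by showing that anomalies take values in the Galois module $\mu^{\otimes2}=\bQ/\bZ(2)$. He then conjectured that the analogy with matrix algebras is complete: Morita classes of holomorphic VOAs over $K$, modulo the level one $E_8$ theory, should form a \emph{vertex Brauer group} isomorphic to $\H^3(K,\mu^{\otimes2})$.

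To make this precise one has to say what Morita equivalence means. We use gauging. Let $K$ have characteristic zero, and let $E$ be the split form over $\bQ$ of the level one $E_8$ VOA.
\begin{itemize}
\item A \emph{theory} is a holomorphic VOA over $\Qb$ that is defined over some number field and is unitary under every embedding $\Qb\to\bC$. A VOA over $K$ is \emph{admissible} if over $\Kb$ it is the base change of a theory.
\item Let $G\subset\Aut(V)$ be a finite $K$-subgroup scheme. A \emph{$G$-orbifold} of $V$ is a holomorphic conformal extension $O\supset V^G$, defined over $K$, such that over $\Kb$ the only simple $V^G$-module occurring in both $V$ and $O$ is $V^G$.
\item \emph{Morita equivalence} of admissible VOAs over $K$ is generated by isomorphisms, by $V\sim O$ for every orbifold $O$ of $V$, and by $V\sim V\otimes E_K$.
\end{itemize}
Admissibility is preserved by tensor products and orbifolds. Two VOAs over $K$ are \emph{forms} of each other if they become isomorphic over $\Kb$.

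\begin{theorem}\label{invariant theorem}
Every admissible VOA $V$ over $K$ has a canonical class $\alpha(V)\in\H^3(K,\mu^{\otimes2})$. It commutes with extension of $K$, is additive under tensor products, and is a Morita invariant. If $K\supset\Qb$ and $V$ is the twist of a theory $V_0$ by a homomorphism $\rho$ from $\Gal(\Kb/K)$ to a finite group of automorphisms, then $\alpha(V)=\rho^*\omega(V_0)$.
\end{theorem}

The \emph{$E_8$ family} consists of the admissible VOAs that can be reached from $E_K$ by finitely many Morita equivalences and changes of form. It contains every form of every even unimodular lattice VOA, by Kneser's neighbor method, and every form of $V^\natural$, by \cite{FLM}. Write $\VBr(K)$ for its set of Morita classes.

\begin{theorem}\label{brauer theorem}
Two forms of an admissible VOA are Morita equivalent if and only if they have the same class $\alpha$. Under tensor product $\VBr(K)$ is a group, and
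$$\alpha:\VBr(K)\longrightarrow\H^3(K,\mu^{\otimes2})$$
is an isomorphism.
\end{theorem}

For example, $\VBr(K)\cong(\bZ/2)^{r}$ for a number field with $r$ real places, and Morita equivalence of forms satisfies the Hasse principle. Two well-known classes of degree three turn out to be instances of $\alpha$.

\begin{theorem}\label{example theorem}
On forms of $E$, which are classified by $E_8$-torsors, $\alpha$ is the Rost invariant times a unit of $\bZ/60$. Hence a torsor has trivial Rost invariant exactly when its VOA is Morita trivial. For a faithful complex representation $X$ of $\bM$, the generic twist of $V^\natural$ has order exactly $24$ in $\VBr(\bC(X)^\bM)$.
\end{theorem}

We do not show that every holomorphic VOA lies in the $E_8$ family. That is what separates Theorem~\ref{brauer theorem} from the unrestricted conjecture, and it is a classification problem even when $K=\bC$; see Section~\ref{closing remarks}.

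The closest earlier result is the main theorem of \cite{JF18}, which determines how the cohomology class $\omega(V)$ of a linear action changes under Galois conjugation. Here we need the anomaly of the Galois action itself. Like \cite{JF18}, we rely on the device of Evans and Gannon \cite{EG} (see also \cite{WWW,Tac}): pass to a group extension that kills a class, let the extension permute tensor factors, and gauge the kernel. The formula in Lemma~\ref{linear lemma} is a case of the finite group T-duality of \cite{JF17,Tac}. Sanford and Snyder have a parallel theorem for invertible fusion categories, where the answer is $\H^3(K,\mathbb G_m)$ \cite{SS}.

There are two main difficulties. First, the tensor category of twisted modules is built by analytic continuation, so it is not clear that Galois conjugation respects it. Section~\ref{orbifolds} shows that it respects the one operation we need, and Section~\ref{semilinear anomaly} uses this to define anomalies of semilinear actions over $\Qb$. Second, $\Aut(V)$ may have positive dimension, so a VOA over $K$ can come from such an action in many ways. Section~\ref{proofs} shows that the choice does not matter, and then proves the three theorems.

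\subsection{Notation and conventions}

Fix $\Qb\subset\bC$. Write $\cG=\Gal(\Qb/\bQ)$ and $\Gamma_K=\Gal(\Kb/K)$, and let $\kappa$ be the cyclotomic character. Put $M=\mu^{\otimes2}$. Using the roots $e^{2\pi i/n}$, we identify $M$ with the group of roots of unity, on which $\sigma$ acts by the power $\kappa(\sigma)^2$. For a finite group $G$, put $\widehat G=\hom(G,M)$. Cohomology is continuous and is written additively.

Holomorphic VOAs are strongly rational, hence finitely generated. Thus $\Aut(V)$ is a linear algebraic group \cite{DG}. If $V$ is unitary, then $\Aut(V)$ is stable under adjoints and so is reductive. Any two unitary structures are related by a unique positive automorphism, so they form the symmetric space of $\Aut(V)$ \cite[Chapter 5]{CKLW}. We describe a unitary structure by its PCT operator $\theta$.

\section{Orbifolds and Galois conjugation}\label{orbifolds}

\subsection{Orbifolds over $\bC$}\label{complex orbifolds}

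Let $U$ be a unitary holomorphic VOA, let $G\subset\Aut(U)$ be finite, and put $W=U^G$. We use the following results.
\begin{enumerate}
\item $W$ is strongly rational \cite{Rie}; a second proof is in \cite{DRW}.
\item $W$ is completely unitary \cite{OAI}. Its simple conformal extensions correspond to connected \'etale algebras in its module category \cite{HKL}, compatibly with intertwining operators \cite{CKM}, and each has a unitary structure extending that of $W$ \cite{CGGH}.
\item The modules for the algebra $U$ in that category form a pointed fusion category $\mathrm{Vect}^\omega[G]$, where $\omega=\omega(U)$. Its simple objects are the twisted modules $U(g)$, and its center is the category of $W$-modules. The class $\omega$ commutes with restriction and is additive under tensor products \cite{Kir,McR,DNR}.
\end{enumerate}

Let $O$ be a $G$-orbifold. Then $\widetilde O=U\boxtimes_WO$ is a separable algebra of dimension $|G|$ in $\mathrm{Vect}^\omega[G]$, and it is connected because $\hom_W(O,U)=\bC$. Hence
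$$\widetilde O=\bigoplus_{g\in G}U(g),\qquad O=\widetilde O^{\,G},$$
and the product of $\widetilde O$ consists of associative isomorphisms $U(g)\boxtimes_UU(h)\to U(gh)$. This identifies the groupoid of $G$-orbifolds with the groupoid of trivializations of $\omega$ \cite{DS}. So orbifolds exist exactly when $\omega=0$, and their isomorphism classes form a torsor under $\H^2(G,M)$. Each has automorphism group $\widehat G$, where $\chi$ acts on $U(g)$ by $\chi(g)$.

For $H\subset G$, restricting the trivialization gives the \emph{restriction}
$$O|_H=\Bigl(\bigoplus_{h\in H}U(h)\Bigr)^H,$$
which is an $H$-orbifold. Restriction is transitive, commutes with tensor products, and induces the usual map $\widehat G\to\widehat H$. If $N\subset G$ is normal, then $G/N$ acts on $O|_N$.

\begin{lemma}\label{stages}
Let $N\subset G$ be normal.
\begin{enumerate}
\item[(a)] A $G$-orbifold $O$ of $U$ is a $G/N$-orbifold of $O|_N$.
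\item[(b)] Let $Q$ be an $N$-orbifold with an action of $G/N$ extending the action on $U^N$. Then every $G/N$-orbifold $O$ of $Q$ is a $G$-orbifold of $U$, and there is a unique isomorphism $Q\cong O|_N$ that is the identity on $U^N$ and on $Q^{G/N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each simple $W$-module occurs in $U(g)$ for exactly one conjugacy class of $g$, which we call its sector. In (a), $(O|_N)^{G/N}$ is the sum of the constituents of $O$ with sector in $N$. The other constituents do not occur in $O|_N$.

In (b), a module for $Q$ twisted by $gN$ restricts to a $gN$-twisted $U^N$-module. So the constituents of $O$ with sector in $N$ make up $Q^{G/N}$, and the only one in the trivial sector is $W$. Thus $O$ is a $G$-orbifold. By Galois descent along $W\subset U^N$, both $Q$ and $O|_N$ are the algebra $U^N\boxtimes_WQ^{G/N}$.
\end{proof}

\subsection{Restriction commutes with conjugation}

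Let $\sigma\in\Aut(\bC)$. A $\sigma$-linear isomorphism $\phi:(U,G,O)\to(U',G',O')$ is a pair of $\sigma$-linear VOA isomorphisms $U\to U'$ and $O\to O'$ that carry $G$ to $G'$ and agree on $W$. Conjugation by $\phi$ changes eigenvalues by $\sigma$ and leaves the exponents of formal variables alone. So it turns a $g$-twisted module into a $g'$-twisted module, where
\begin{equation}\label{sector rule}
g'=(\phi g\phi^{-1})^{1/\kappa(\sigma)}.
\end{equation}
The projection $p_g:O\to U(g)$ spans $\hom_W(O,U(g))$. Hence there is a unique $\sigma$-linear map $\widetilde\phi:\widetilde O\to\widetilde O'$ that extends $\phi$, sends $U(g)$ to $U'(g')$, and intertwines the twisted actions of $U$ and $U'$. By uniqueness, $\phi\mapsto\widetilde\phi$ respects composition. Taking $\phi=(g,\mathrm{id}_O)$ recovers the action of $g$ on $\widetilde O$.

For $H\subset G$ and $H'=\phi H\phi^{-1}$, we therefore get a map of modules $\phi_H:O|_H\to O'|_{H'}$. We make no claim that $\widetilde\phi$ preserves the product of $\widetilde O$. However:

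\begin{proposition}\label{galois restriction}
$\phi_H$ is an isomorphism of VOAs.
\end{proposition}

\begin{proof}
For $k\in G$, let $I_k$ be the space of intertwining operators of $W$-modules $O\times O\to U(k)$. By adjunction,
$$I_k=\hom_U(\widetilde O\boxtimes_U\widetilde O,U(k)).$$
It has a basis $\cY_{g,h}$ indexed by the pairs with $gh=k$, given by $p_g\otimes p_h$ followed by the product of $\widetilde O$. Let $\pi:O\to O|_H$ be the projection. The vertex operators of $O$ and $O|_H$ satisfy
\begin{equation}\label{two products}
p_kY_O=\sum_{gh=k}\cY_{g,h},\qquad p_kY_{O|_H}\circ(\pi\otimes\pi)=\sum_{gh=k,\ g,h\in H}\cY_{g,h}\quad(k\in H).
\end{equation}
For $L\subset G$, let $I_k^L$ be the span of those $\cY_{g,h}$ with $\langle g,h\rangle=L$. We will describe $I^L_k$ algebraically.

For $\cY\in I_k$, $u\in U$, $a,b\in O$, and $w$ in the graded dual of $U(k)$, consider the Puiseux series
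$$f_\cY(u)=\bigl\langle w,\,Y(u,z)\,\cY(a,1)b\bigr\rangle\in\bC((z^{-1/|G|})).$$
Each coefficient is a finite sum. The series converges for $|z|>1$ and continues to a multivalued function on $\bC\smallsetminus\{0,1\}$, with regular singularities \cite{Hua}. It is a matrix coefficient of a morphism $U\boxtimes O\boxtimes O\to U(k)$. Continuation around $0$ or $1$ precomposes that morphism with the double braiding of $U$ and one copy of $O$.

Suppose $\cY=\cY_{g,h}$ and put $L=\langle g,h\rangle$. The morphism factors through the $U$-bilinear product $U(g)\boxtimes_UU(h)\to U(k)$. By the definition of a twisted module, the two double braidings therefore replace $u$ by $g^{\pm1}u$ and $h^{\pm1}u$. So the branches of $f_\cY(u)$ are the $f_\cY(lu)$ with $l\in L$. In particular $f_\cY(u)$ is algebraic over $\bC(z)$. Let $\Tr$ be the normalized trace from algebraic Puiseux series to $\bC(z)$, and let $e_L=|L|^{-1}\sum_{l\in L}l$. Then
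\begin{equation}\label{trace rule}
\Tr f_\cY(u)=f_\cY(e_Lu)\qquad\text{for all }u,a,b,w.
\end{equation}

Conversely, for a fixed $L$, equation \eqref{trace rule} cuts out exactly $I_k^L$. Indeed, $U\boxtimes_WU$ is a sum of copies of $U$ indexed by $G$. So the functionals $(u,a,b,w)\mapsto f_{\cY_{g,h}}(xu)$, for $x\in G$ and $gh=k$, correspond to a basis of $\hom_W(U\boxtimes O\boxtimes O,U(k))$ and are linearly independent. If $\sum c_{g,h}\cY_{g,h}$ satisfies \eqref{trace rule}, then $c_{g,h}(e_{\langle g,h\rangle}-e_L)=0$ for every pair.

The trace is read off from the minimal polynomial, so it commutes with applying $\sigma$ to coefficients. Hence transport by $\phi$ and $\widetilde\phi$ carries $I_k^L$ onto $I_{k'}^{\phi L\phi^{-1}}$. It carries $p_kY_O$ to $p_{k'}Y_{O'}$, so it also matches the sums of their components over $L\subset H$. By \eqref{two products}, $\phi_H$ preserves vertex operators on $\pi(O)\otimes\pi(O)$.

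Finally, $O|_H$ is a sum of pairwise nonisomorphic simple $U^H$-modules, one for each conjugacy class of $H$, and $\pi(O)$ projects nontrivially to each. So $\pi(O)$ generates $O|_H$. Two $U^H$-intertwining operators that agree on generating subspaces are equal.
\end{proof}

Equation \eqref{sector rule} contributes one factor of $\kappa(\sigma)$ to the action of $\phi$ on automorphisms of $O$, and conjugation of scalars contributes another. Thus the identification of $\Aut(O/W)$ with $\hom(G,M)$ is Galois equivariant. This is the source of $\mu^{\otimes2}$, as in \cite{JF18}.

\subsection{Semilinear actions}

From now on we work over $\Qb$. Twisted modules of a theory, orbifolds, and isomorphisms between orbifolds are all defined over number fields, since they are given by finitely many algebraic equations over such fields with finitely many solutions up to isomorphism.

Let $\Gamma$ be a profinite group with a homomorphism to $\cG$. Write $\Gamma^0$ for the kernel and $\overline\Gamma$ for the image. All homomorphisms between such groups will lie over $\cG$. A \emph{$\Gamma$-theory} is a theory with a semilinear action of $\Gamma$ in which every vector has open stabilizer. By finite generation, $\Gamma^0$ acts through a finite quotient.

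Let $N\subset\Gamma^0$ be finite, normal in $\Gamma$, and faithful on the $\Gamma$-theory $U$. An \emph{equivariant $N$-orbifold} is an $N$-orbifold $Q$ with a $\Gamma/N$-theory structure extending that of $U^N$. When $N=\Gamma^0$, we call $Q$ a \emph{descent} of $U$. There are two basic operations.
\begin{itemize}
\item Suppose $\Gamma'\to\Gamma$ maps a normal subgroup $N'\subset\Gamma'$ injectively into $N$. By Proposition~\ref{galois restriction}, $Q|_{N'}$ is an equivariant $N'$-orbifold of the $\Gamma'$-theory $U$.
\item A cocycle $\lambda:\Gamma/N\to\widehat N$ gives a \emph{twist} $Q^\lambda$, on which $\gamma$ acts by $\lambda(\gamma)\gamma$. Any two equivariant structures on $Q$ differ by a twist.
\end{itemize}
These operations commute, and Lemma~\ref{stages} holds equivariantly by its uniqueness clause. Let
$$\d:\H^1(\Gamma/N,\widehat N)\to\H^3(\Gamma/N,M)$$
be the cup product with the extension class in $\H^2(\Gamma/N,N^{\mathrm{ab}})$. Up to sign it is the Lyndon--Hochschild--Serre differential $\d_2$. It is natural for maps of extensions. We fix its sign so that the next lemma holds.

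\begin{lemma}\label{linear lemma}
Suppose $\Gamma$ and $\Gamma'$ are finite and act linearly. Then $\omega(Q^\lambda)=\omega(Q)+\d\lambda$, and $\omega(Q|_{N'})$ is the pullback of $\omega(Q)$ to $\Gamma'/N'$.
\end{lemma}

\begin{proof}
Tensoring with a faithful $\Gamma/N$-theory adds the same class to both sides of each formula, so we may assume that $\Gamma$ is faithful. We may also replace $\Gamma'$ by its image. Twisted $Q$-modules form the fusion category of $\widetilde Q$-bimodules in $\mathrm{Vect}^\omega[\Gamma]$ \cite{Ost,DMNO}. The module twisted by $a\in\Gamma/N$ is $B_a=\bigoplus_{x\mapsto a}U(x)$, with the right action determined by the action of $\Gamma$ on $\widetilde Q$.

Choose bimodule isomorphisms $B_a\otimes B_b\cong B_{ab}$. Their components are isomorphisms $U(x)\boxtimes_UU(y)\cong U(xy)$ for all $x,y\in\Gamma$. The failure of these components to associate is the inflation of a cocycle representing $\omega(Q)$. Keeping only the components with $x,y\in\Gamma'$ gives the corresponding data for $Q|_{N'}$, which proves the second claim.

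Write $y=n_yj(yN)$ for a set-theoretic section $j$. Twisting the right action by $\lambda$ multiplies the $(x,y)$ component by $\lambda(xN)(xn_yx^{-1})^{\pm1}$. The coboundary of this cochain is the inflation of the standard cocycle for $\pm\d\lambda$.
\end{proof}

\subsection{Real places}

Let $F\subset\Qb$ be a subfield. By Tate's theorem \cite[Chapter VIII]{NSW}, $\H^4(F,M)=0$, and $\H^3(F,M)$ is the group of locally constant $\bZ/2$-valued functions on the real places of $F$.

Let $O$ be a $\Gamma_F$-theory and let $c\in\Gamma_F$ be an involution. Embed $\Qb$ in $\bC$ so that $c$ is complex conjugation. By Cartan's fixed point theorem, any finite group of linear and antilinear automorphisms of a unitary holomorphic VOA commutes with some PCT operator. Two such operators are related by a positive automorphism commuting with the group. Choose $\theta$ commuting with $c$, and let $s_c(O)\in\H^3(\bZ/2,M)=\bZ/2$ be the anomaly of the linear involution $c\theta$.

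This number records whether the twisted module has weights in $\frac12\bZ$ or in $\frac14+\frac12\bZ$, so it does not depend on the choices. It is locally constant in $c$, because the descent datum is defined over a number field. We obtain a class
$$s(O)\in\H^3(F,M),$$
additive under tensor products. For $E$, the involution $c\theta$ is the Cartan involution with fixed algebra $\mathfrak{so}_{16}$. Its twisted module has lowest weight $\frac12$, so $s(E)=0$.

\begin{lemma}\label{real lemma}
Let $O$ be a descent of a $\Gamma$-theory $U$. Then $s(O^\nu)=s(O)+\d\nu$ for $\nu\in\H^1(\overline\Gamma,\widehat{\Gamma^0})$. If $\Gamma'\to\Gamma$ is injective on $H=\Gamma'^0$, then $s(O|_H)$ is the restriction of $s(O)$.
\end{lemma}

\begin{proof}
Both statements can be checked one involution at a time, so assume $\overline{\Gamma'}=\overline\Gamma=\langle c\rangle$. Choose a PCT operator $\theta$ of $U$ commuting with $\Gamma$. Its restriction to $U^{\Gamma^0}$ extends to a PCT operator of $O$. The extension is unique, since a positive automorphism in the finite group $\widehat{\Gamma^0}$ is trivial. So it commutes with $c$ and with $\widehat{\Gamma^0}$.

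The antilinear involution $\theta_H$ of $O|_H$ given by Proposition~\ref{galois restriction} is again a PCT operator. To see this, take $a\neq0$ in the constituent of $O$ belonging to a conjugacy class $C$ of $\Gamma^0$. Let $a_D$ be the component of $\pi a$ belonging to an $H$-class $D\subset C$. Taking the vacuum coefficient in \eqref{two products} shows that the Hermitian square of $a_D$ is $|D|/|C|$ times that of $a$. An invariant Hermitian form on a simple unitary module is positive once it is positive on one vector.

Now compose every antilinear operator with the relevant PCT operator. This makes all the actions linear, and it commutes with twisting and restriction. Apply Lemma~\ref{linear lemma}.
\end{proof}

\section{The anomaly of a semilinear action}\label{semilinear anomaly}

The idea is to tensor a $\Gamma$-theory with an explicit theory so that the product can be gauged, and then to read off the anomaly from the explicit factor.

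\subsection{Covers and standard theories}

A \emph{cover} of $\Gamma$ is a surjection $\Delta\to\Gamma$ of profinite groups with finite kernel, always denoted $N$.

\begin{lemma}\label{effacement}
Every class in $\H^3(\Gamma,M)$ has the form $\d\lambda$ for some cover with $N$ abelian. Given a cover $\Delta$, each of the following classes dies on passing to a larger cover $\Delta'\to\Delta\to\Gamma$:
\begin{enumerate}
\item[(a)] a class in $\H^2(N,M)$, or a class $\lambda\in\H^1(\Gamma,\widehat N)$ with $\d\lambda=0$;
\item[(b)] if $\Gamma^0$ is finite, a class in $\H^2(\Delta^0,M)$, in $\H^3(\Delta^0,M)$, or in $\H^2(\overline\Gamma,\widehat{\Delta^0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a surjection $\Phi\to\Delta$ from a free profinite group. Then $\Phi$ is the inverse limit of covers $\Delta'$, so it suffices to work with $\Phi$. Every closed subgroup $J\subset\Phi$ has $\H^q(J,M)=0$ for $q\ge2$. If $J$ is normal, it follows that
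$$\d_2:\H^i(\Phi/J,\H^1(J,M))\to\H^{i+2}(\Phi/J,M)$$
is an isomorphism for $i\ge1$. Apply this with $J=\ker(\Phi\to\Gamma)$ and $i=1$. Apply it also with $J=\Phi^0$ and $i=2$, where the target is $\H^4(\overline\Gamma,M)=0$. For the first sentence, replace $N$ by $N^{\mathrm{ab}}$.
\end{proof}

Let $S$ be a finite group with $\H_1(S)=\H_2(S)=0$ that permutes the factors of $P=E^{\otimes n}$ faithfully and without anomaly. The $S$-orbifold of $P$ is unique up to unique isomorphism. It is therefore equivariant for $S\times\cG$, and by Lemma~\ref{real lemma} it has $s=s(P)=0$.

A homomorphism $\Delta\to S$ makes $P$ a $\Delta$-theory, which we call \emph{standard}. If a finite normal subgroup $N\subset\Delta^0$ of $\Delta$ acts faithfully, write $P_N$ for the restriction to $N$ of the $S$-orbifold. It is an equivariant $N$-orbifold. Tensor products of standard theories are standard.

Every such $N$ acts faithfully on some standard theory. Indeed, embed a suitable finite quotient of $\Delta$ in $S=\mathrm{SL}_m(\mathbb F_2)$ with $m\ge5$, and take $|S|$ copies of a faithful permutation action.

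\subsection{Presentations}

Let $V$ be a $\Gamma$-theory, with $\Gamma^0$ finite for now. A \emph{presentation} of $V$ consists of a cover $\Delta$, a standard $\Delta$-theory $P$, and a descent $O$ of $V\otimes P$, such that $O|_N\cong V\otimes P_N$ as $N$-orbifolds. Here $\Delta^0$ must act faithfully on $V\otimes P$. The isomorphism need not be equivariant, so there is a well-defined $\lambda\in\H^1(\Gamma,\widehat N)$ with
$$O|_N\cong V\otimes P_N^\lambda$$
equivariantly. Put
\begin{equation}\label{definition of alpha}
\alpha(V)=s(O)-\d\lambda\in\H^3(\Gamma,M),
\end{equation}
where $s(O)$ is inflated from $\overline\Gamma$.

Presentations can be pulled back. Let $\Gamma'\to\Gamma$ be a homomorphism with $\Gamma'^0$ finite, lifted to a map of covers $\Delta'\to\Delta$. Let $P'$ be a standard theory on which $\Delta'^0$ is faithful. Then
\begin{equation}\label{pullback}
O'=(O\otimes P'_{\Delta'^0})|_{\Delta'^0}
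\end{equation}
is a descent of $V\otimes P\otimes P'$. By transitivity of restriction, $O'|_{N'}\cong V\otimes(P\otimes P')_{N'}^{\lambda'}$, where $\lambda'$ is the pullback of $\lambda$. By Lemma~\ref{real lemma}, $s(O')$ is the pullback of $s(O)$. So $O'$ is a presentation, and its class \eqref{definition of alpha} is the pullback of the original one.

\begin{proposition}\label{presentations exist}
Presentations exist, even with $\Delta^0$ faithful on $P$, and they all give the same class $\alpha(V)$.
\end{proposition}

\begin{proof}
Formula \eqref{pullback} also makes sense for orbifolds that are not equivariant. We enlarge $\Delta$ four times using Lemma~\ref{effacement}.

First kill the anomaly of $V$ on $\Delta^0$, and choose $P$ faithful on $\Delta^0$. Then $V\otimes P$ has a $\Delta^0$-orbifold. Next kill $\H^2(\Delta^0,M)$. All these orbifolds then have isomorphic pullbacks, so we get an orbifold $O$ whose isomorphism class is $\Delta$-invariant. The lifts of $\overline\Gamma$ to $O$ form an extension of $\overline\Gamma$ by $\widehat{\Delta^0}$. By Proposition~\ref{galois restriction}, the corresponding extension for $O'$ is its pushout along $\widehat{\Delta^0}\to\widehat{\Delta'^0}$. A third enlargement therefore splits it and gives a descent. Finally, kill the class in $\H^2(N,M)$ by which $O|_N$ and $V\otimes P_N$ differ.

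Given two presentations, pull both back so that they have the same $\Delta$ and the same $P$. Pull back again to kill $\H^2(\Delta^0,M)$. The two descents are now isomorphic as orbifolds, so they are $O$ and $O^\nu$ for some $\nu\in\H^1(\overline\Gamma,\widehat{\Delta^0})$. Replacing $O$ by $O^\nu$ adds $\nu|_N$ to $\lambda$, and so adds the inflation of $\d\nu$ to $\d\lambda$. By Lemma~\ref{real lemma} it adds the same class to $s(O)$.
\end{proof}

For arbitrary $\Gamma$, the action factors through a quotient whose kernel over $\cG$ is finite, and we define $\alpha(V)$ by inflation.

\begin{proposition}\label{properties}
The class $\alpha$ commutes with pullback along $\Gamma'\to\Gamma$ and is additive under tensor products. Moreover:
\begin{enumerate}
\item[(a)] If $V'$ is an equivariant $G$-orbifold of $V$, then $\alpha(V)$ is the inflation of $\alpha(V')$.
\item[(b)] For a linear action of a finite group, $\alpha(V)=\omega(V)$. For a standard theory, $\alpha=0$.
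\item[(c)] If $\Gamma^0$ is finite, $N$ is abelian, and $\Delta^0$ is faithful on $P$, then $\alpha(P_N^\lambda)=\d\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Pullback was treated above. For additivity, take presentations $O_1,O_2$ with the same cover and restrict $O_1\otimes O_2$ to the diagonal copy of $\Delta^0$.

(a) We may assume $\Gamma^0$ finite. Take a presentation $(\Delta,P,O)$ of the $\Gamma/G$-theory $V'$, with $\Delta^0$ faithful on $P$. The fiber product $\Gamma\times_{\Gamma/G}\Delta$ is a cover of $\Gamma$ with kernel $N$. By Lemma~\ref{stages}, $O$ is a descent of $V\otimes P$ for this cover, and $O|_{G\times N}=V'\otimes P_N^\lambda$. Restricting further gives $O|_N=V\otimes P_N^\lambda$. So the same $O$ and $\lambda$ present $V$.

(b) In the linear case $s(O)=0$. By Lemma~\ref{stages}, both $P_N$ and $V\otimes P_N^\lambda$ have $\Gamma$-orbifolds, if we take $\Delta$ faithful on $P$. Both are therefore nonanomalous, and Lemma~\ref{linear lemma} gives $\omega(V)+\d\lambda=0$. When $\Gamma^0=1$, a theory is its own presentation and $\alpha=s$. With (a), this gives the claim about standard theories.

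(c) Let $\Delta\times_\Gamma\Delta$ act on $P\otimes P$. The diagonal copy of $N$ is normal; put $U=(P\otimes P)_N$, with $\Gamma$ acting through the diagonal copy of $\Delta$. By Lemma~\ref{stages}, $Q=P_N\otimes P_N$ is an orbifold of $U$ by the abelian group $B=(N\times N)/N$. Since $Q^{\widehat B}=U^B$, the theory $U$ is in turn an equivariant $\widehat B$-orbifold of the $(\widehat B\rtimes\Gamma)$-theory $Q$.

Now $U$ has the descent $(P\otimes P)_{\Delta^0}$, which has $s=0$. By Lemma~\ref{stages} it is also a descent of the $(\widehat B\rtimes\Gamma)$-theory $Q$. The cocycle $(\lambda,-\lambda)$ takes values in $\widehat B$, and so defines a section $\Gamma\to\widehat B\rtimes\Gamma$. Restricting along it gives a descent $O$ of $P_N^\lambda\otimes P_N^{-\lambda}$ with $s(O)=0$. By Lemma~\ref{stages} again, $O$ is a presentation of $P_N^\lambda$ with cocycle $-\lambda$.
\end{proof}

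\section{Proofs of the theorems}\label{proofs}

\subsection{Frames}\label{frames}

Fix $\Qb\subset\Kb$, so that $\Gamma_K$ maps to $\cG$. A \emph{frame} of an admissible VOA $V$ over $K$ is a $\Gamma_K$-stable theory $V_0\subset V_{\Kb}$ with $V_0\otimes_{\Qb}\Kb=V_{\Kb}$. A frame is a $\Gamma_K$-theory, so it has a class $\alpha(V_0)\in\H^3(K,M)$. Conversely, every $\Gamma_K$-theory $V_0$ is a frame of $(V_0\otimes\Kb)^{\Gamma_K}$.

For a $K$-torus $T$, write $T(\Qb)=\hom(X^*(T),\Qb^\times)\subset T(\Kb)$. A frame is \emph{adapted} to $T\subset\Aut(V)$ if $T(\Qb)$ preserves it.

\begin{lemma}\label{frames exist}
Let $G\subset\Aut(V)$ be a finite $K$-subgroup scheme, possibly trivial, and let $T$ be a maximal $K$-torus of its normalizer. There is a frame adapted to $T$ and preserved by $G(\Kb)$.
\end{lemma}

\begin{proof}
Ignore Galois stability at first. The theories $V_0$ that span $V_{\Kb}$ and are preserved by $G$ form one orbit of the normalizer. They exist because homomorphisms from a finite group to an algebraic group are rigid. They are conjugate by the Nullstellensatz.

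The normalizer is reductive, and its maximal tori and Weyl group elements can be realized over $\Qb$. So those $V_0$ that are also adapted to $T$ form a torsor under $T(\Kb)/T(\Qb)$. This is a uniquely divisible discrete $\Gamma_K$-module, so the torsor has a fixed point.
\end{proof}

If $\Aut(V)$ is finite, the frame is unique. In general we will connect any two frames by families over the affine line, and show that $\alpha$ is constant in such families.

\subsection{Ramification}

Let $V$ be admissible over a field $F$ and let $\varphi:\mu_n\to\Aut(V)$ be a homomorphism over $F$. By \eqref{sector rule}, the module twisted by $\varphi(e^{2\pi i/n})$ is isomorphic to all of its $\Gamma_F$-conjugates. Let $b(V,\varphi)\in\Br(F)$ be the obstruction to defining it over $F$. Recall that $\Gamma_{F((t))}=\widehat\bZ(1)\rtimes\Gamma_F$.

\begin{lemma}\label{residue lemma}
\begin{enumerate}
\item[(a)] Suppose $b(V,\varphi)=0$, and let $V_0$ be a frame preserved by $\varphi$. Then the class of $V_0$ as a $\Gamma_{F((t))}$-theory, with inertia acting by $\varphi$, is inflated from $\Gamma_F$. Also $b(V,\varphi|_{\mu_d})=0$ for every $d\mid n$.
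\item[(b)] If $\varphi$ extends to a cocharacter $\psi:\mathbb G_m\to\Aut(V)$ over $F$, then $b(V,\varphi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $C=\mu_{n^2}$. Inflation from $\mu_n$ to $C$ kills the anomaly. Let $P$ be a standard $(C\rtimes\Gamma_F)$-theory on which $C$ is faithful. Then $V_0\otimes P$ has a $C$-orbifold $O$, which is unique because $C$ is cyclic. The lifts of $\Gamma_F$ to $O$ form an extension by $\widehat C=\mu_{n^2}$.

This extension acts on each summand $(V_0\otimes P)(\zeta)$ of $\widetilde O$. For $\zeta=e^{2\pi i/n^2}$ its kernel acts faithfully by scalars. Since $P_C$ is equivariant, $\Gamma_F$ itself acts on each $P(\zeta)$. So the class of the extension maps to $\pm b(V,\varphi)$ under the injection $\H^2(F,\mu_{n^2})\to\Br(F)$. Hence $O$ can be made equivariant. The first claim follows from Proposition~\ref{properties}. The second follows because $\Gamma_F$ now acts on every summand of $\widetilde O$.

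(b) Choose a frame $V_0$ adapted to a maximal torus containing $\psi$, and put $g_m=\psi(e^{2\pi i/m})$. For $\tau$ on the imaginary axis, the graded trace of $g_m$ on $V_0$ tends to the character of $V_0$ as $m\to\infty$, by dominated convergence. The substitution $\tau\mapsto-1/\tau$ turns this trace into the character of $V_0(g_m)$ \cite[Section 5]{EMS}, and it fixes the character of $V_0$.

By the continuity theorem for Laplace transforms, the positive measures $\sum_h\dim V_0(g_m)_h\,\delta_h$ on $[0,\infty)$ converge to the corresponding measure for $V_0$. So for large $m$, the part of $V_0(g_m)$ of weight less than $\frac12$ is one-dimensional. A one-dimensional weight space forces $b(V,\psi|_{\mu_m})=0$. Take $m$ divisible by $n$ and apply (a).
\end{proof}

\begin{lemma}\label{homotopy lemma}
Let $V$ be admissible over $K$ and let $\mathcal V$ be any frame of $V_{K(t)}$. Then $\alpha(\mathcal V)$ lies in the subgroup $\H^3(K,M)\subset\H^3(K(t),M)$.
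\end{lemma}

\begin{proof}
By the Faddeev exact sequence \cite[Part I, \S9]{GMS}, it suffices to show that all residues vanish. So let $V$ be defined over $F$, and let $\mathcal V$ be a frame of $V_{F((t))}$. Restricting the action to $\Gamma_F$ makes $\mathcal V$ a frame of some $V'$ over $F$. Inertia acts by a homomorphism $\varphi:\mu_n\to\Aut(V')$ over $F$. By Lemma~\ref{residue lemma}, we need only extend $\varphi$ to a cocharacter.

Put $x=t^{1/n}$. We have an identification $V'((x))=V((x))$, degree by degree. It is equivariant for $\mu_n$, which rescales $x$ on both sides and acts by $\varphi$ on $V'$ and trivially on $V$. Filter $V'$ by letting $\mathrm{Fil}^i$ be the image of $V'[[x]]\cap x^iV[[x]]$ modulo $x$. This filtration is defined over $F$, and $\varphi(\zeta)$ acts on $\mathrm{gr}^i$ by $\zeta^i$.

Over $\overline F$ the identification is an $\overline F((x))$-point of a reductive group. The Cartan decomposition shows that the filtration is split by a cocharacter over $\overline F$. The splitting cocharacters form a torsor under the unipotent $F$-group $R$ of automorphisms that preserve the filtration and act trivially on $\mathrm{gr}$. So there is one, say $\psi$, over $F$. The homomorphisms $\varphi$ and $\psi|_{\mu_n}$ agree modulo $R$. In characteristic zero they are therefore conjugate under $R(F)$, and a conjugate of $\psi$ extends $\varphi$.
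\end{proof}

\subsection{Independence of the frame}

\begin{proposition}\label{frame independence}
All frames of an admissible VOA $V$ over $K$ have the same class.
\end{proposition}

\begin{proof}
\emph{Step 1: frames adapted to one maximal torus $T$.} Let them be $V_0$ and $V_1=xV_0$, where $x\in T(\Kb)$ is Galois invariant modulo $T(\Qb)$. Choose a Galois extension $L/K$, of degree $m$, that splits $T$ and over which $x$ is defined. Then $\mathrm N_{L/K}(x)\equiv x^m$ modulo $T(\Qb)$.

Interpolating coordinates gives $y(t)\in T(L(t))$ with $y(0)=1$ and $y(1)=x$. Let $x(t)$ be an $m$th root of $\mathrm N_{L/K}\,y(t)$. Then $\mathcal V=x(t)V_0$ is a frame of $V_{K(t)}$. For $a\in\{0,1\}$, Hensel's lemma writes $x(t)$ as an $m$th root of $\mathrm N_{L/K}\,y(a)$ times an element of $T(K[[t-a]])$. So over $K((t-a))$ the frames $\mathcal V$ and $V_a$ are equivariantly isomorphic. Since $\H^3(K,M)$ injects into $\H^3(K((t-a)),M)$, Lemma~\ref{homotopy lemma} gives $\alpha(V_0)=\alpha(V_1)$. Call this class $\alpha(V,T)$.

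\emph{Step 2: changing the torus.} Let $T_0,T_1$ be maximal $K$-tori. Choose regular elements $X_a\in\operatorname{Lie}T_a$ over $K$. The connected centralizer $T_t$ of $(1-t)X_0+tX_1$ is a maximal torus over $K(t)$, and it specializes to $T_a$ at $t=a$. The scheme of elements conjugating one maximal torus to another is smooth, so $T_t$ is conjugate to $T_a$ over $K[[t-a]]$. By Lemma~\ref{homotopy lemma}, $\alpha(V_{K(t)},T_t)$ is constant. It therefore equals both $\alpha(V,T_0)$ and $\alpha(V,T_1)$.

\emph{Step 3: arbitrary frames.} It suffices to compare $p$-primary parts, so we may restrict to a Sylow subgroup and assume that $\Gamma_K$ is pro-$p$. We claim that every frame $V_0$ is then adapted to a maximal $K$-torus. Equivalently, $\mathfrak g=\operatorname{Lie}\Aut(V_0)$ has a $\Gamma_K$-stable Cartan subalgebra over $\Qb$.

We prove this for any reductive $\mathfrak g$ with such a semilinear action, by induction on the dimension. If $\Gamma_K^0$ acts trivially, the action defines a form of $\mathfrak g$ over a subfield of $\Qb$, and that form has a Cartan subalgebra. Otherwise the image of $\Gamma_K^0$ is a nontrivial finite normal subgroup of a pro-$p$ group, so it contains a central element $z\ne1$. The fixed algebra $\mathfrak g^z$ is proper, reductive and $\Gamma_K$-stable, so it has a stable Cartan subalgebra. The centralizer of that subalgebra is a Cartan subalgebra of $\mathfrak g$ \cite[Lemma 8.1]{Kac}.
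\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariant theorem}]
Define $\alpha(V)$ to be the class of any frame. Changing the embedding $\Qb\subset\Kb$ conjugates all the data in a presentation, so by Section~\ref{orbifolds} it does not change the class. Frames pass to field extensions and tensor products.

Let $O$ be a $G$-orbifold of $V$, and choose a frame $V_0$ preserved by $G$. Orbifolds of $V_0$ and their automorphisms are all defined over $\Qb$. So $O_{\Kb}$ has a unique $\Qb$-form containing $V_0^G$. By uniqueness it is $\Gamma_K$-stable. It is thus a frame of $O$ and an equivariant orbifold of $V_0$. All the claims now follow from Proposition~\ref{properties}.
\end{proof}

\subsection{The classification}

Put $\Gamma=\Gamma_K$, and use the same symbol for a $\Gamma$-theory and the VOA over $K$ that it frames. Call the theories $P_N^\lambda$ \emph{models}. Taking fiber products of covers shows that a tensor product of models is a model, and that the classes $\d\lambda$ add.

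\begin{lemma}\label{trivial models}
If $\d\lambda=0$, then $P_N^\lambda$ is Morita trivial.
\end{lemma}

\begin{proof}
First let $\lambda=0$, and let $D\subset S$ be the image of $\Delta$. Restricting the $S$-orbifold to $D$ gives a theory $P_D$, on which $\Gamma$ acts through $\cG$. Over $K$ it is an orbifold of $E_K^{\otimes n}$. By Lemma~\ref{stages} it is also an orbifold of $P_N$, by a twisted form of $D/N$. So $P_N$ is trivial.

In general, Lemma~\ref{effacement} gives a cover $f:\Delta'\to\Delta$ on which $\lambda$ dies. Let $P'$ be a standard $\Delta'$-theory on which $N'$ is faithful, and put
$$B=\{(n,n')\in N\times N': n\equiv f(n')\bmod[N,N]\}.$$
This subgroup is normal in $\Delta\times_\Gamma\Delta'$. Together with the graph of $f$ it generates a cover of $\Gamma$ with kernel $B$. Restricting $P_N^\lambda\otimes P'_{N'}$ to that cover gives the twist of $(P\otimes P')_B$ by
$$(\lambda,0)|_B=(0,f^*\lambda)|_B=0.$$
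By Lemma~\ref{stages}, $P_N^\lambda\otimes P'_{N'}$ is an orbifold of $(P\otimes P')_B$ over $K$. Both $(P\otimes P')_B$ and $P'_{N'}$ are trivial by the first paragraph.
\end{proof}

By Lemmas~\ref{effacement} and~\ref{trivial models}, the rule $u(\d\lambda)=[P_N^\lambda]$ defines a homomorphism from $\H^3(K,M)$ to the monoid of Morita classes. Every class is inflated from a quotient of $\Gamma$ with finite kernel over $\cG$. So Proposition~\ref{properties}(c) gives
\begin{equation}\label{section}
\alpha(u(x))=x.
\end{equation}

\begin{lemma}\label{forms differ by models}
If $V_1$ and $V_2$ are admissible and are forms of each other, then $[V_2]=[V_1]\,u(x)$ for some $x$.
\end{lemma}

\begin{proof}
Chernousov, Gille and Reichstein prove that a reductive $K$-group, possibly disconnected, has a finite $K$-subgroup to which all of its torsors reduce \cite{CGR}. So $V_2$ is the twist of $V_1$ by a cocycle in a finite $K$-subgroup $G\subset\Aut(V_1)$. Choose a frame $V$ of $V_1$ preserved by $G$. It is a $(G\rtimes\Gamma)$-theory, and $V_i=j_i^*V$ for two sections $j_1,j_2:\Gamma\to G\rtimes\Gamma$.

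A presentation of $V$ gives a model $Q$ for $G\rtimes\Gamma$ and a descent of $V\otimes Q$. Restricting that descent to $G$ gives an equivariant $G$-orbifold. It is a single $\Gamma$-theory, and over $K$ it is an orbifold of both $V_1\otimes j_1^*Q$ and $V_2\otimes j_2^*Q$. Each $j_i^*Q$ is a model, so its class lies in the image of $u$ and is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{brauer theorem}]
Applying $\alpha$ in Lemma~\ref{forms differ by models} and using \eqref{section} gives $x=\alpha(V_2)-\alpha(V_1)$. Together with Theorem~\ref{invariant theorem}, this proves the first sentence. The same lemma shows that $\VBr(K)$ is contained in the image of $u$. Conversely, $P_N^\lambda$ is a form of the trivial class $P_N$, so it lies in the $E_8$ family. Hence $u$ maps onto $\VBr(K)$, and by \eqref{section} it is inverse to $\alpha$.
\end{proof}

\subsection{$E_8$ and the Monster}

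\begin{proof}[Proof of Theorem~\ref{example theorem}]
The automorphism group of $E$ is the split group $E_8$, and $\alpha(E)=0$. So $\alpha$ is a normalized invariant of $E_8$-torsors of degree three. Such invariants form a cyclic group of order $60$, generated by the Rost invariant \cite[Part II]{GMS}. It suffices to find values of $\alpha$ of orders $n=4,5,6$.

Let $\varpi$ be the fundamental coweight of a node with mark $n$, and put $g=\exp(2\pi i\varpi/n)$. The centralizer $H$ of $g$ is semisimple with $\pi_1(H)=\bZ/n$. The weights of the twisted module $E(g)$ lie in the translate of the $E_8$ lattice by $\pm\varpi/n$. So $\pi_1(H)$ acts on $E(g)$ by a faithful character.

Every central element of a simply connected semisimple group is the commutator of two elements of finite order \cite{BFM}. Hence there are commuting $h,k\in H$ of finite order whose lifts to $E(g)$ have commutator of order $n$. Up to sign, this commutator is the value of $\omega(E)$ on the three-torus with holonomies $g,h,k$ \cite{DPR}. Take $K=\Qb((x))((y))((z))$, so that $\Gamma_K=\widehat\bZ^3$, and twist $E$ by $(g,h,k)$. By Theorem~\ref{invariant theorem}, $\alpha$ has order $n$.

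For the Monster, put $K=\bC(X)^\bM$. The class of the generic twist is the image of $\omega^\natural$ in $\H^3(K,M)$. The kernel of $\H^3(\bM,M)\to\H^3(K,M)$ is the image of $\mathrm{CH}^2(\mathrm B\bM)$ \cite{Pey}. Since $\bM$ is perfect, that group is generated by second Chern classes of representations \cite{Tot}.

By \cite[\S\S3.2--3.4]{JF17}, all these Chern classes vanish on a binary dihedral subgroup of order $16$, on which $\omega^\natural$ has order $8$. They also vanish on the subgroup generated by an element of class $3\mathrm C$, on which $\omega^\natural$ is nonzero. As $\omega^\natural$ has order $24$, so does its image. Theorem~\ref{brauer theorem} completes the proof.
\end{proof}

\subsection{Further remarks}\label{closing remarks}

The map $u$ splits $\alpha$ on the monoid of all admissible VOAs over $K$ up to Morita equivalence. That monoid is therefore the product of $\H^3(K,\mu^{\otimes2})$ and the monoid of families, in which changes of form are also allowed. With the definitions used here, the conjecture of \cite{JF18} holds for all admissible VOAs exactly when there is only one family.

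Over $\bC$, that asks for every theory to be connected to a power of $E_8$ by finite group orbifolds. It is a version of the question studied by M\"oller and Rayhaun \cite{MR}, who also allow noninvertible symmetries to be gauged. Nothing in this paper bears on it. We have also left open the value of the unit in Theorem~\ref{example theorem}, and the case of positive characteristic.

\end{document}
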